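\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\PT}{\operatorname{PT}}
\newcommand{\AT}{\operatorname{AT}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\st}{\mathrm{st}}

\title[Legendrian surgery creates Giroux torsion]{Infinitely many tight hyperbolic contact manifolds on which Legendrian surgery creates Giroux torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Legendrian surgery on a knot can turn a tight contact $3$--manifold with no Giroux torsion and no planar torsion into a universally tight one with arbitrarily large Giroux torsion. The initial manifold can be a hyperbolic homology sphere, or it can be hyperbolic and weakly fillable. We also show that every tight contact $3$--manifold is Stein cobordant, in both directions, to infinitely many hyperbolic ones.
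\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Giroux torsion is the basic local obstruction to filling a tight contact $3$--manifold. Gay \cite{Gay} proved that $(Y,\xi)$ is not strongly fillable if its torsion $\Tor(Y,\xi)$ is positive. Ghiggini, Honda and Van Horn-Morris \cite{GHV} proved that the Ozsv\'ath--Szab\'o invariant $c(\xi)$ then vanishes, as conjectured in \cite{Gh}. Later Wendl \cite{We1} placed Giroux torsion in an infinite hierarchy of obstructions called planar torsion. The least order $\PT(Y,\xi)$ of planar torsion is $0$ exactly when $\xi$ is overtwisted, is at most $1$ if there is Giroux torsion, and is $\infty$ if $\xi$ is strongly fillable.

Legendrian surgery preserves fillability and the non-vanishing of $c(\xi)$, and it can be used to remove Giroux torsion: see Lisca and Stipsicz \cite{LS}. This leads to the question whether it can ever create torsion. In other words, if $(Y',\xi')$ is obtained from $(Y,\xi)$ by Legendrian surgery, must
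\begin{equation}\label{monotone}
\Tor(Y',\xi')\le \Tor(Y,\xi) \qquad\text{and}\qquad \PT(Y',\xi')\ge \PT(Y,\xi)\,?
\end{equation}
Both inequalities hold if $\xi$ is strongly fillable, and the first holds if $c(\xi)\neq0$. Latschev and Wendl \cite[Theorem~1]{LW} showed that the analogue of the second holds for their algebraic torsion. They also proved the second inequality itself when $(Y,\xi)$ belongs to a family of circle-invariant examples \cite[Corollary~3]{LW}. Both there and in \cite{We1} this is presented as a higher order version of the statement that Legendrian surgery preserves tightness. (For that statement see Wand \cite{Wa}; we make no use of it.) As far as we know, it has remained open whether \eqref{monotone} holds for surgeries between tight manifolds. We prove that both inequalities fail, by an arbitrarily large amount.

\begin{thm}\label{main}
For every $n\geq1$ there are infinitely many pairwise non-homeomorphic hyperbolic integral homology spheres $Y$, each with a tight contact structure $\xi$ and a Legendrian knot $K$, such that
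\begin{enumerate}
\item $\Tor(Y,\xi)=0$ and $\PT(Y,\xi)=\infty$, and
\item Legendrian surgery on $K$ gives a universally tight integral homology sphere with Giroux torsion at least $n$.
\end{enumerate}
\end{thm}

If we do not insist on homology spheres, we can prescribe the torsion after the surgery exactly.

\begin{thm}\label{exact}
Let $n,k\geq1$.
\begin{enumerate}
\item There are infinitely many weakly fillable hyperbolic contact manifolds with $\Tor=0$ and $\PT=\infty$ on which Legendrian surgery along a knot gives a tight $3$--torus with $\Tor=n$.
\item There are infinitely many tight hyperbolic contact manifolds with $\Tor=0$ and $\PT=\infty$ on which Legendrian surgery along a knot gives a tight manifold with $\PT=k$.
\end{enumerate}
\end{thm}

Both theorems come from the following way of decomposing a surgery.

\begin{thm}\label{factor}
Let $(Y_+,\xi_+)$ be a tight contact manifold obtained from $(Y_0,\xi_0)$ by Legendrian surgery on a knot. Then there are contact manifolds $(Y_j,\xi_j)$, $j\geq1$, with the $Y_j$ hyperbolic and pairwise non-homeomorphic, such that
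\begin{enumerate}
\item there is a Stein cobordism from $(Y_0,\xi_0)$ to $(Y_j,\xi_j)$ which is an integral homology cobordism, and
\item $(Y_+,\xi_+)$ is obtained from $(Y_j,\xi_j)$ by Legendrian surgery on a knot.
\end{enumerate}
\end{thm}

\begin{cor}\label{equiv}
For every tight contact manifold $(Y,\xi)$ there are infinitely many pairwise non-homeomorphic hyperbolic contact manifolds $(Y_j,\xi_j)$ such that there is a Stein cobordism from $(Y,\xi)$ to $(Y_j,\xi_j)$, and $(Y,\xi)$ is obtained from $(Y_j,\xi_j)$ by Legendrian surgery on a knot.
\end{cor}

Thus no property which is inherited along Stein cobordisms can force a tight contact manifold to contain an essential torus. In Section~\ref{further} we deduce that there are hyperbolic contact manifolds which are weakly but not strongly fillable, and others which are Liouville but not Stein fillable.

Our strategy comes from Ghiggini \cite{Gh}. He built hypertight manifolds with torsion by joining two Seifert pieces with a rotating layer. He then exhibited them as Legendrian surgeries on manifolds in which the essential torus has disappeared, and he observed that Hofer's argument makes every Legendrian surgery on a hypertight manifold tight. In his construction the manifold without the torus is overtwisted. We arrange for it to lie \emph{above} a hypertight manifold in the cobordism order, so that Hofer's argument applies to it.

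\begin{rem}
The use of complicated arcs to build homology cobordisms to hyperbolic manifolds is due to Myers \cite{My1,My2}. Invertible smooth homology cobordisms made of one $1$--handle and one $2$--handle appear in Mukherjee \cite{Mu}. For the standard $S^3$, Corollary~\ref{equiv} is close to the work of Conway, Etnyre and Tosun \cite{CET} on contact $(+1)$--surgery along the boundary of a Lagrangian disc. The first tight hyperbolic manifolds with $c(\xi)=0$ were found by Baldwin and Etnyre \cite{BE}. What is added here is a way to make the intermediate manifold hyperbolic while controlling the contact structures at both ends.
\end{rem}

\subsection*{Conventions}
Unless we say otherwise, contact manifolds are closed, connected and $3$--dimensional, with positive cooriented contact structures. A Stein cobordism is built by attaching Weinstein $1$--handles and $2$--handles to the top of a piece of a symplectisation. A $1$--handle changes the upper boundary by connected sum with $(S^1\times S^2,\xi_{\st})$. A $2$--handle changes it by Legendrian surgery, whose framing is one less than the contact framing. Stein cobordisms are exact, and each of weak, strong, Liouville and Stein fillability passes from the lower end to the upper end. Weakly fillable manifolds are tight. For these standard facts see \cite{Ge,EH}.

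%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of the toroidal contact manifolds}\label{construction}

In this section we build the two ends of the cobordism to which Theorem~\ref{factor} will be applied. Recall that $\Tor(Y,\xi)$ is the supremum of the integers $n\geq1$ such that
\[
\bigl(T^2\times[0,1],\ \ker(\cos(2\pi nz)\,dx-\sin(2\pi nz)\,dy)\bigr)
\]
embeds in $(Y,\xi)$, and is $0$ if there is no such integer. A contact structure is \emph{hypertight} if one of its contact forms has no contractible closed Reeb orbit.

\begin{thm}[Hofer]\label{hofer}
If there is an exact symplectic cobordism with hypertight lower end and upper end $(Y,\xi)$, then $\xi$ is tight. In particular hypertight contact structures are tight.
\end{thm}

This is the cobordism form of the main theorem of \cite{Ho}. It is stated for Legendrian surgeries in \cite[Proposition~7.1]{Gh} and for all exact cobordisms in \cite[Section~1.1]{We2}. See also the refinement for nondegenerate forms in \cite[Theorem~1.2]{CW}.

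Let $\alpha_0$ be the ellipsoid contact form on $S^3\subset\mathbb{C}^2$ whose Reeb flow is $(z,w)\mapsto(e^{2it}z,e^{3it}w)$. A regular orbit is a trefoil. It has an invariant neighbourhood $S^1\times D^2$ on which $\alpha_0=c\,d\theta+r^2d\phi$ for a constant $c>0$. Let $X$ be the complement of a smaller open tube $\{r<r_0\}$. Then $\partial X$ is incompressible in $X$. Every Reeb orbit in $X$ is closed and has non-zero linking number with the removed trefoil, so neither it nor any of its iterates is contractible in $X$.

Take two copies $X_1,X_2$ of $X$ and set
\[
M=X_1\cup\bigl(T^2\times[-1,1]\bigr)\cup X_2 .
\]
Here $T^2=\R^2/\Z^2$, and the middle piece is oriented by $dx\wedge dy\wedge dt$. We choose the gluing maps to be linear and compatible with the orientations, and to send the Seifert longitude of $X_1$ to the $x$--direction and that of $X_2$ to the $y$--direction. By the Mayer--Vietoris sequence $M$ is an integral homology sphere.

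The form $\alpha_0$ on the two copies of $X$ extends to collars of $T^2\times\{\pm1\}$ in the middle piece, where it can be written as
\begin{equation}\label{layer}
f(t)\bigl(\cos\varphi(t)\,dx-\sin\varphi(t)\,dy\bigr),\qquad f>0,\quad\varphi'>0 .
\end{equation}
Every form of this type is a positive contact form. Near $t=1$ the function $\varphi$ is determined only up to a multiple of $2\pi$. So for a given $n\geq1$ we can extend $f$ and $\varphi$ over $[-1,1]$ in such a way that $f>0$, $\varphi'>0$ and
\[
\varphi(1)-\varphi(-1)>2\pi(n+2).
\]
We call $\zeta_n$ the resulting contact structure on $M$.

\begin{prop}\label{hypertight}
The contact structure $\zeta_n$ is hypertight and universally tight.
\end{prop}

\begin{proof}
We argue as in \cite[Section~2]{Gh}. The Reeb field of \eqref{layer} is tangent to the tori $T^2\times\{t\}$, and is constant and non-zero on each of them. Hence a closed orbit stays in one of the three pieces of $M$, and it is not contractible in that piece. The pieces are $\pi_1$--injective, because they are glued along incompressible tori. So $\zeta_n$ is hypertight.

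Finite covers of $(M,\zeta_n)$ are hypertight too, hence tight. Since $M$ is Haken, $\pi_1(M)$ is residually finite \cite{He}. An overtwisted disc in the universal cover would therefore project injectively to some finite cover, which is impossible.
\end{proof}

Choose $t_0$ with $\varphi(-1)<\varphi(t_0)\leq\varphi(-1)+\pi$ and $\cos\varphi(t_0)=0$. The characteristic foliation of $T^2\times\{t_0\}$ consists of circles in the $x$--direction. Let $K$ be one of them, and let $(M',\zeta_n')$ be the result of Legendrian surgery on $K$.

\begin{prop}\label{top}
The manifold $M'$ is an integral homology sphere, $\zeta'_n$ is universally tight, and $\Tor(M',\zeta_n')\geq n$.
\end{prop}

\begin{proof}
The knot $K$ is parallel to the Seifert longitude of $X_1$. Its contact framing is the framing given by the torus, which is its Seifert framing. So $M'$ is a $(-1)$--surgery on a knot in a homology sphere, and is a homology sphere.

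The interval $(\varphi(t_0),\varphi(1))$ is longer than $2\pi(n+1)$, so it contains $[2\pi m,2\pi(m+n)]$ for some integer $m$. The corresponding layer is disjoint from $K$ and survives the surgery. Hence $\Tor(M',\zeta_n')\geq n$.

Perform the surgery inside a thin layer $N$ around $T^2\times\{t_0\}$ whose boundary tori have rational slopes. Legendrian surgery on a closed leaf turns $N$ into another thickened torus $N'$ with a contact structure of the form \eqref{layer}: see \cite[Section~3.1]{BE}. Such a layer is universally tight, since its universal cover embeds in the standard $\R^3$. The two components of $M\setminus N$ are $\pi_1$--injective in $M$, so they are universally tight by Proposition~\ref{hypertight}. The tori $\partial N'$ are pre-Lagrangian and incompressible in $M'$. By Colin's gluing theorem \cite{Co2}, a contact manifold obtained by gluing universally tight pieces along incompressible pre-Lagrangian tori is universally tight. This applies to $(M',\zeta'_n)$.
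\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Decomposition of a Legendrian surgery}\label{decomposition}

We prove Theorem~\ref{factor} by attaching a $1$--handle and then two $2$--handles. One of the $2$--handles is the given one. The other will cancel the $1$--handle, but only after the given one has been attached. The first lemma says that this cancellation can be recognised smoothly.

\begin{lemma}\label{cancel}
Let $(Y,\xi)$ be tight, and let $h$ be a Legendrian knot in $(Y,\xi)\#(S^1\times S^2,\xi_{\st})$. Suppose that $h$ meets some smoothly embedded sphere $S$ transversely in exactly one point. Then Legendrian surgery on $h$ gives a manifold contactomorphic to $(Y,\xi)$.
\end{lemma}

\begin{proof}
We use three known results.
\begin{itemize}
\item A connected sum of tight manifolds is tight \cite{Co1}.
\item Each of $S^3$ and $S^1\times S^2$ has a unique tight contact structure up to contactomorphism \cite{El1}.
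\item A tight manifold is a contact connected sum of prime tight manifolds, and the summands are unique up to order and contactomorphism \cite{DG}.
\end{itemize}

A regular neighbourhood of $S\cup h$ is a copy of $S^1\times S^2$ minus a ball, in which $h=S^1\times\{\mathrm{pt}\}$. Make its boundary sphere convex by a small perturbation. The ambient manifold is tight, so we can cut along this sphere and cap off with standard balls. This gives a decomposition into tight summands
\[
(Y,\xi)\#(S^1\times S^2,\xi_{\st})\cong(Y'',\xi'')\#(S^1\times S^2,\xi_{\st}),
\]
with $h$ lying in the last summand. By uniqueness of the prime decomposition, $(Y'',\xi'')\cong(Y,\xi)$.

Any integral surgery on $S^1\times\{\mathrm{pt}\}\subset S^1\times S^2$ gives $S^3$. The contact structure produced on this $S^3$ by Legendrian surgery on $h$ is Stein fillable, hence standard. So surgery on $h$ in the connected sum gives $(Y'',\xi'')\#(S^3,\xi_{\st})\cong(Y,\xi)$.
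\end{proof}

Following Myers, we call a compact connected orientable $3$--manifold with non-empty boundary \emph{excellent} if it is irreducible, is boundary-irreducible, is not a ball, and every properly embedded incompressible surface of Euler characteristic zero in it is boundary-parallel. We need the following two results from \cite[Theorem~1.1 and Lemma~2.1]{My2}.
\begin{enumerate}
\item[(M1)] In a compact connected orientable $3$--manifold without spherical boundary components, every properly embedded arc is homotopic, relative to its endpoints, to a properly embedded arc with excellent exterior.
\item[(M2)] Let $E'$ be obtained by cutting a compact connected $3$--manifold $E$ along a properly embedded two-sided surface $F$, and let $F_+,F_-\subset\partial E'$ be the two copies of $F$. Suppose that the components of $E'$ are excellent, that $F_+\cup F_-$ and the closure of its complement in $\partial E'$ are incompressible in $E'$, and that each component of $F$ has negative Euler characteristic. Then $E$ is excellent.
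\end{enumerate}
By Thurston's hyperbolisation theorem \cite{Th1}, the interior of an excellent manifold whose boundary is a torus has a complete hyperbolic metric of finite volume.

\begin{lemma}\label{knot}
Let $T$ be a non-separating torus in a closed connected oriented $3$--manifold $Z$, and let $p\in T$. There is a knot $h\subset Z$ with hyperbolic complement which meets $T$ only at $p$, and does so transversely.
\end{lemma}

Note that $T$ is allowed to be compressible, and $Z$ to be reducible.

\begin{proof}
Cut $Z$ along $T$. The result $A$ is connected and is bounded by two tori, which contain the two copies $p_\pm$ of $p$. By (M1) there is an arc in $A$ from $p_-$ to $p_+$ with excellent exterior $E'$. This arc closes up to a knot $h\subset Z$ which meets $T$ only at $p$.

The exterior $E$ of $h$, cut along the once-punctured torus $F=T\cap E$, is $E'$. The boundary of $E'$ is a surface $F_+\cup C\cup F_-$ of genus two, where $C$ is an annulus. Each of $F_+$, $F_-$ and $C$ is $\pi_1$--injective in $\partial E'$, and hence in $E'$ because $E'$ is boundary-irreducible. Since $\chi(F)=-1$, (M2) shows that $E$ is excellent.
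\end{proof}

From now on let $K\subset(Y_0,\xi_0)$ be a Legendrian knot on which Legendrian surgery gives the tight manifold $(Y_+,\xi_+)$. Attach a Weinstein $1$--handle away from $K$. We call
\[
(Z,\eta)=(Y_0,\xi_0)\#(S^1\times S^2,\xi_{\st})
\]
the new upper boundary, and $\Sigma\subset Z$ the belt sphere. Legendrian surgery on $K\subset(Z,\eta)$ gives
\[
(Z_+,\eta_+)=(Y_+,\xi_+)\#(S^1\times S^2,\xi_{\st}).
\]

\begin{lemma}\label{torus}
There is a smoothly embedded torus $T\subset Z$, homologous to $\pm\Sigma$, which contains $K$ as an essential curve and induces on $K$ the framing of the Legendrian surgery.
\end{lemma}

\begin{proof}
Push $K$ off itself in the direction of the surgery framing. Thicken the push-off to a solid torus $V$, disjoint from $\Sigma$, which has $K$ as a longitude on its boundary. Then $\partial V$ induces the surgery framing on $K$.

The manifold $Z\setminus(V\cup\Sigma)$ is connected, so it contains an arc running from $\partial V\setminus K$ to $\Sigma$. Let $T$ be the connected sum of $\partial V$ and $\Sigma$ along this arc. Since $\partial V$ is null-homologous, $[T]=\pm[\Sigma]$.
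\end{proof}

In particular $T$ is non-separating. It is only a smooth surface, and no compatibility with the contact structure will be required of it.

\begin{proof}[Proof of Theorem~\ref{factor}]
Apply Lemma~\ref{knot} to $T$ and a point $p\in T\setminus K$. The resulting knot $h$ is disjoint from $K$, because $K\subset T$. Fix a tubular neighbourhood $U$ of $h$ disjoint from $K$. Let $h_0\subset U$ be a Legendrian approximation of $h$, and let $h_j\subset U$ be obtained from $h_0$ by $j$ stabilisations. Each $h_j$ is the image of $h$ under a smooth ambient isotopy supported in $U$. Let $T_j$ be the image of $T$ under the same isotopy. Then $T_j$ has the properties listed in Lemma~\ref{torus}, and it meets $h_j$ transversely in one point. We define $(Y_j,\xi_j)$ by Legendrian surgery on $h_j\subset(Z,\eta)$.

\emph{Hyperbolicity.} The manifolds $Y_j$ are Dehn fillings of the exterior of $h$. The slopes are pairwise distinct, since each stabilisation lowers the contact framing by one. By Thurston's Dehn surgery theorem \cite{Th1,Th2}, $Y_j$ is hyperbolic for all large $j$, and its volume tends to that of $Z\setminus h$ while staying strictly below it. So infinitely many volumes occur. By Mostow rigidity we can pass to a subsequence, which we renumber, along which the $Y_j$ are hyperbolic and pairwise non-homeomorphic.

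\emph{The lower cobordism.} The $1$--handle and the $2$--handle attached along $h_j$ form a Stein cobordism $W_j$ from $(Y_0,\xi_0)$ to $(Y_j,\xi_j)$. We have $h_j\cdot\Sigma=\pm h_j\cdot T_j=\pm1$, so the two handles cancel algebraically and $H_*(W_j,Y_0;\Z)=0$. By duality $H_*(W_j,Y_j;\Z)=0$ as well. This proves (1).

\emph{The upper cobordism.} The knot $K$ survives as a Legendrian knot in $(Y_j,\xi_j)$. Surgery on it gives the result of Legendrian surgery on the link $K\cup h_j\subset(Z,\eta)$. This is also the result of Legendrian surgery on $h_j\subset(Z_+,\eta_+)$.

Choose a tubular neighbourhood $\nu$ of $K$ which misses $h_j$ and meets $T_j$ in an annulus. Since $K$ is essential in $T_j$, the closure of $T_j\setminus\nu$ is an annulus too. The surgery framing of $K$ is the one given by $T_j$, so the two boundary curves of this annulus bound disjoint meridian discs of the surgery solid torus in $Z_+$. Adding these discs produces an embedded sphere in $Z_+$ which meets $h_j$ transversely in one point. By Lemma~\ref{cancel}, Legendrian surgery on $h_j\subset(Z_+,\eta_+)$ gives $(Y_+,\xi_+)$. This proves (2).
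\end{proof}

\begin{proof}[Proof of Corollary~\ref{equiv}]
Let $(Y_0,\xi_0)=(Y,\xi)\#(S^1\times S^2,\xi_{\st})$, and let $K$ be a Legendrian knot smoothly isotopic to the core circle of the second summand. By Lemma~\ref{cancel}, Legendrian surgery on $K$ gives $(Y,\xi)$. Apply Theorem~\ref{factor}, and precede the cobordism in (1) by the $1$--handle cobordism from $(Y,\xi)$ to $(Y_0,\xi_0)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Torsion and incompressible tori}\label{tori}

Our next task is to show that a tight hyperbolic manifold has no torsion of either kind. This is well known for Giroux torsion, but we need it for planar torsion of every order.

\begin{dfn}
An embedded torus $T\subset(Y,\xi)$ \emph{realises} a slope if a simple closed curve of that slope, framed by $T$, is smoothly isotopic as a framed knot to a Legendrian knot with its contact framing.
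\end{dfn}

\begin{lemma}\label{slopes}
If $\xi$ is tight and $T$ realises every slope, then $T$ is $\pi_1$--injective.
\end{lemma}

\begin{proof}
If not, the loop theorem gives a compressing disc for $T$. The boundary of this disc is an unknot, on which $T$ induces the Seifert framing. Its Legendrian representative has Thurston--Bennequin invariant $0$. This contradicts the Bennequin inequality for tight manifolds \cite{El1}.
\end{proof}

We now list the features of Wendl's definition \cite[Section~2]{We1} which we will use. A planar $k$--torsion domain is a compact connected contact manifold $D$, possibly with boundary. Its interior contains a link $B$ (the binding) and a union of tori $I$ (the interface). There is a fibration $\pi\colon D\setminus(B\cup I)\to S^1$, and the components of its fibres are called pages. There is also a contact form $\alpha$ for the contact structure. These data satisfy the following conditions.
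\begin{enumerate}
\item[(P1)] Near each component of $B$, $I$ and $\partial D$ there are coordinates $(\theta,\rho,\phi)$, with $\theta,\phi\in\R/\Z$, in which that component is $\{\rho=0\}$ and $d\pi=\sgn(\rho)\,d\phi$ for $\rho\neq0$. Near $B$ the pair $(\rho,\phi)$ consists of polar coordinates. Near $I$ the coordinate $\rho$ takes both signs, and near $\partial D$ it is non-negative.
\item[(P2)] The Reeb field of $\alpha$ is positively transverse to the pages, and positively tangent to their boundaries.
\item[(P3)] There is a proper non-empty subdomain $D^P\subset D\setminus\partial D$, bounded by interface tori, whose pages have genus zero and $k+1$ boundary components.
\end{enumerate}
The definition has one further condition, which excludes certain symmetric examples and plays no role here. The number $\PT(Y,\xi)$ is the least $k$ for which such a domain embeds in $(Y,\xi)$, or $\infty$ if there is none. By \cite[Theorem~3]{We1}, $\PT(Y,\xi)=0$ if and only if $\xi$ is overtwisted.

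\begin{lemma}\label{interface}
Let $D\subset(Y,\xi)$ be a planar $k$--torsion domain with $k\geq1$, and let $T$ be a component of $\partial D^P$. Then $T$ realises every slope.
\end{lemma}

\begin{proof}
Orient the pages by $d\alpha$. By (P2) there is $\delta>0$ with the following property: in all the neighbourhoods of (P1), for $0<r\leq\delta$, the form $\alpha$ is positive on the circles $\{|\rho|=r\}$ in the pages, oriented as the boundary of the side $\{|\rho|\geq r\}$. We may also assume that $\alpha(\partial_\theta)>0$ on the neighbourhood $\{|\rho|\leq\delta\}$ of $T$.

\emph{Slopes other than that of the $\theta$--circles.} We use the deformation from Giroux's proof that an open book supports a unique contact structure. Let $\chi\colon D\to[0,1]$ be a non-decreasing function of $|\rho|$ on each neighbourhood $\{|\rho|\leq\delta\}$, equal to $0$ near $\rho=0$ and to $1$ near $|\rho|=\delta$. Extend it by $1$ elsewhere. For $s\geq0$ put $\alpha_s=\alpha+s\chi\,d\pi$. Then
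\[
\alpha_s\wedge d\alpha_s=\alpha\wedge d\alpha+s\chi\,d\pi\wedge d\alpha+s\,\alpha\wedge d\chi\wedge d\pi .
\]
The second term is non-negative by (P2), and the third is non-negative by the choice of $\delta$. So $\alpha_s$ is a contact form, and it equals $\alpha$ near $\partial D$. By Gray's theorem, $\ker\alpha_s$, extended by $\xi$ outside $D$, is isotopic to $\xi$. It is therefore enough to realise the slope for one value of $s$.

On the torus $T_\rho$ parallel to $T$ at level $\rho\in[-\delta,\delta]$, the form $\alpha_s$ restricts to
\[
a\,d\theta+\bigl(b+s\sgn(\rho)\chi\bigr)\,d\phi ,
\]
where $a>0$ and $b$ are smooth functions of $(\theta,\rho,\phi)$ independent of $s$. The characteristic foliation of $T_\rho$ is thus non-singular, and its leaves are the solutions of
\[
\frac{d\theta}{d\phi}=-\frac{b+s\sgn(\rho)\chi}{a}.
\]
Let $\tau_s(\rho)\in\R$ be the translation number of the time-one map of this equation, with $\theta$ lifted to $\R$. It is continuous in $\rho$, and $\tau_s(\pm\delta)\to\mp\infty$ as $s\to\infty$. Hence for each rational number $u/v$ in lowest terms there are $s$ and $\rho$ with $\tau_s(\rho)=u/v$.

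By Poincar\'e's theorem, $T_\rho$ then has a closed leaf which winds $u$ times in the $\theta$--direction and $v$ times in the $\phi$--direction. This leaf is Legendrian. The contact planes are transverse to $T_\rho$ along it, so its contact framing is the torus framing.

\emph{The slope of the $\theta$--circles.} Let $P$ be a page of $D^P$ with the collars $\{|\rho|<\delta\}$ removed. The form $\beta=\alpha|_P$ is a Liouville form, and its Liouville field $v$ points outward along $\partial P$. The Reeb flow gives a neighbourhood $P\times[-\epsilon,\epsilon]$ on which $\alpha=dz+\beta$. The contact vector field $z\partial_z+v$ is transverse to the boundary $S$ of this neighbourhood once its corners are rounded. So $S$ is convex, with dividing set $\Gamma=\partial P\times\{0\}$.

Let $\gamma\subset P\times\{\epsilon\}$ be a curve parallel to a component of $\partial P$ adjacent to $T$. Since $P$ has $k+1\geq2$ boundary components, the closure of every component of $S\setminus(\Gamma\cup\gamma)$ meets $\Gamma$. By the Legendrian realisation principle \cite[Theorem~3.7]{Hon}, an isotopy of $S$ through convex surfaces makes $\gamma$ Legendrian. As $\gamma$ is disjoint from $\Gamma$, its contact framing is the one given by $S$.

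Thus $\gamma$ is isotopic, as a framed knot, to a $\theta$--circle on $T$ with the framing given by the page. The page is transverse to $T$ along this circle, so that framing is also the one given by $T$.
\end{proof}

\begin{prop}\label{notorsion}
If $\xi$ is a tight contact structure on a closed hyperbolic manifold $Y$, then $\Tor(Y,\xi)=0$ and $\PT(Y,\xi)=\infty$.
\end{prop}

\begin{proof}
The group $\pi_1(Y)$ contains no $\Z^2$, so by Lemma~\ref{slopes} no torus in $Y$ realises every slope. In a Giroux torsion layer every slope occurs as a closed leaf of one of the parallel tori, so the middle torus would realise every slope. Hence $\Tor(Y,\xi)=0$. Tightness excludes planar $0$--torsion, and Lemma~\ref{interface} excludes planar $k$--torsion for $k\geq1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Computation of the torsion}\label{computation}

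\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{factor} to the surgery of Section~\ref{construction}, with $(Y_0,\xi_0)=(M,\zeta_n)$ and $(Y_+,\xi_+)=(M',\zeta_n')$. The upper end is tight by Proposition~\ref{top}, as required.

Each of the hyperbolic manifolds $Y_j$ is homology cobordant to $M$, so it is an integral homology sphere. It is the upper end of a Stein cobordism from a hypertight manifold, by Proposition~\ref{hypertight}. Hence $\xi_j$ is tight by Theorem~\ref{hofer}, and Proposition~\ref{notorsion} gives (1). Legendrian surgery on a knot in $(Y_j,\xi_j)$ produces $(M',\zeta_n')$, and Proposition~\ref{top} gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
For (1), consider $T^3=\R^3/\Z^3$ with the contact structure
\[
\sigma_n=\ker\bigl(\cos(2\pi(n+1)z)\,dx-\sin(2\pi(n+1)z)\,dy\bigr).
\]
Giroux proved that $\sigma_n$ is weakly fillable \cite{Gi1} and has torsion exactly $n$ \cite{Gi2}. Apply Corollary~\ref{equiv} to $(T^3,\sigma_n)$. The manifolds $(Y_j,\xi_j)$ are weakly fillable, being upper ends of Stein cobordisms from a weakly fillable manifold. So they are tight, and Proposition~\ref{notorsion} applies to them.

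For (2), let $G$ be a closed surface divided by a multicurve $\Gamma$ with $k+1$ components into two connected pieces, one of genus zero and one of positive genus. Let $\xi_\Gamma$ be the circle-invariant contact structure on $S^1\times G$ with dividing set $\Gamma$. Then $\PT(S^1\times G,\xi_\Gamma)=k$ by \cite[Corollary~3]{LW}. No component of $\Gamma$ is contractible, so $\xi_\Gamma$ is hypertight \cite[Section~1.1]{We1}. Apply Corollary~\ref{equiv} to this manifold. The manifolds $(Y_j,\xi_j)$ are tight by Theorem~\ref{hofer}, and again Proposition~\ref{notorsion} applies.
\end{proof}

\begin{rem}
The proof of Theorem~\ref{exact}(1), which already disproves both inequalities in \eqref{monotone}, does not use Theorem~\ref{hofer}. The result quoted from \cite{LW} in part (2) does not depend on the foundations of symplectic field theory, because it is also proved in Hutchings's appendix to that paper.
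\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further examples}\label{further}

The manifolds $(Y,\xi)$ and $(Y_j,\xi_j)$ of Corollary~\ref{equiv} are joined by Stein cobordisms in both directions. Hence they admit exactly the same kinds of symplectic fillings, and every known separation between notions of fillability can be carried over to hyperbolic manifolds. Hyperbolic examples which are tight but not weakly fillable are due to Baldwin and Etnyre \cite{BE}. Hyperbolic examples which are strongly but not Liouville fillable are due to Min \cite{Mi}. We obtain the remaining two cases.

\begin{cor}\label{fillings}
Infinitely many closed hyperbolic $3$--manifolds carry a contact structure which is weakly but not strongly fillable. Infinitely many carry a contact structure which is Liouville but not Stein fillable.
\end{cor}

\begin{proof}
For the first claim, apply Corollary~\ref{equiv} to $(T^3,\sigma_1)$, which is weakly fillable \cite{Gi1} but not strongly fillable \cite{El2}. For the second, apply it to one of Bowden's reducible contact manifolds which are Liouville but not Stein fillable \cite{Bo}.
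\end{proof}

The same reasoning applies to any invariant which is monotone under Stein cobordisms. Let $\AT$ denote the least order of algebraic torsion. Latschev and Wendl proved that $\AT\leq\PT$, and remarked that they knew no example where the inequality is strict \cite[Section~1.1]{LW}. An example with $\AT=0$ is Avdek's tight manifold with vanishing contact homology \cite{Av}. We get examples of every positive order. Unlike the other results of this article, the next corollary assumes the foundations of symplectic field theory, as the definition of $\AT$ in \cite{LW} does.

\begin{cor}
For every $k\geq1$ there are infinitely many tight hyperbolic contact manifolds with $\AT=k$ and $\PT=\infty$.
\end{cor}

\begin{proof}
The manifold $(S^1\times G,\xi_\Gamma)$ in the proof of Theorem~\ref{exact}(2) has $\AT=k$ by \cite[Theorem~4]{LW}. The invariant $\AT$ does not decrease from the lower to the upper end of an exact cobordism \cite[Theorem~1]{LW}. So the hyperbolic manifolds constructed in that proof have $\AT=k$ too.
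\end{proof}

Finally, the cobordism map of a Legendrian surgery sends the Ozsv\'ath--Szab\'o invariant of the upper end to that of the lower end \cite{OS}. By \cite{GHV}, the tight hyperbolic homology spheres of Theorem~\ref{main} therefore have $c(\xi)=0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Final considerations}

Our construction proves that the hyperbolic manifolds are tight, but it says nothing about their covers. It therefore leaves room for a restricted form of \eqref{monotone}.

\begin{question}
Can Legendrian surgery on a universally tight contact manifold increase the Giroux torsion?
\end{question}

Moreover, the manifolds in Theorems~\ref{main} and~\ref{exact} depend on $n$. The theorems show that the torsion after a surgery is not bounded in terms of the torsion before it. They do not exclude a bound in terms of some other invariant of the initial manifold.

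\begin{question}
Let $(Y,\xi)$ be the upper end of a Stein cobordism from a hypertight manifold. Is the Giroux torsion bounded on the set of all Legendrian surgeries on $(Y,\xi)$?
\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
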